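\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{coro}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{ejem}[teo]{Example}
\newtheorem{obser}[teo]{Remark}
\newtheorem{parra}[teo]{}
\renewenvironment{proof}{\noindent\textit{Proof: }}{\hspace*{\fill}$\square$\medskip}

\def\CC{\mathbb{C}}\def\EE{\mathbb{E}}\def\FF{\mathbb{F}}\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}\def\ZZ{\mathbb{Z}}
\def\A{\mathcal{A}}\def\M{\mathcal{M}}\def\O{\mathcal{O}}
\def\SH{\mathbf{SH}}\def\BM{\mathrm{BM}}\def\one{\mathbf{1}}
\DeclareMathOperator{\CH}{CH}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
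\DeclareMathOperator{\Th}{Th}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{On the order of the top Chern class of the Hodge bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $n_g$ be the denominator of $B_{2g}/4g$. We prove that $n_g$ annihilates the top Chern class $\lambda_g$ of the Hodge bundle in the integral Chow ring of the stack $\A_g$ of principally polarized abelian varieties, over any field. This removes the factor $(g-1)!$ from the bound of Ekedahl and van der Geer. In characteristic zero we show that the order of $\lambda_g$ is exactly $n_g$ for every even $g$; for odd $g$ we determine it up to a factor $2$. We also construct the degree zero motivic polylogarithm of an abelian scheme, with poles along the $c$-torsion, inverting only $c$.

The upper bound and the polylogarithm both come from a nilpotence theorem that holds for any abelian scheme and any oriented ring spectrum.
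\end{abstract}

\section*{Introduction}

Let $\pi\colon A\to S$ be an abelian scheme of relative dimension $g\geq 1$ over a smooth variety, let $E=\pi_*\Omega^1_{A/S}$ be its Hodge bundle, and put $\lambda_i=c_i(E)$. The Grothendieck-Riemann-Roch formula, applied to $\O_A$, gives
\begin{equation}\label{Rational}
\lambda_g=0\quad\text{in }\CH^g(S)_\QQ
\end{equation}
(\emph{cf.} \cite{vdG}). Thus $\lambda_g$ is a torsion class on the moduli stack $\A_g$, and one may ask for its order. For $g=1$ the answer is $12$, by Mumford's computation of the Picard group of the stack of elliptic curves.

Ekedahl and van der Geer studied the general case in \cite{EvdG}. Let $n_g$ denote the denominator of $B_{2g}/4g$, so that
$$
n_1=24,\qquad n_2=240,\qquad n_3=504,\qquad n_4=480,\qquad\dots
$$
They proved that the order of $\lambda_g$ divides $(g-1)!\,n_g$ and, in characteristic zero, that it is a multiple of $n_g/2$. This leaves a gap of $2(g-1)!$, which has two different origins.

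The factorial appears when one passes from $K$-theory to cycles. The integral Riemann-Roch theorem of Pappas does not remove it: it yields a multiple of the same bound (\cite[\S 2.4]{Pappas}). The decomposition of the motive of $A$ by Deninger-Murre and K\"unnemann (\cite{DM}, \cite{Kun}) has rational coefficients, and its refinement in \cite{Fourier} inverts every prime dividing $n_g$. In singular cohomology there is no factorial, by an argument of Sullivan (\cite{Sullivan}).

The factor $2$ is already present in topology, where $\lambda_g$ is, up to sign, the Euler class of $\Sp_{2g}(\ZZ)$. Finite subgroups cannot detect it, since on them the Euler class is killed by $n_g/2$ (\cite{EM}). The value $n_g/2$ is also the denominator of $\zeta(1-2g)$, and it is the right one for $g=1$.

Here we remove the factorial for all $g$, and we show that for even $g$ the order is the larger of the two candidates.

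\medskip
\noindent\textbf{Theorem \ref{Main}} {\it Let $k$ be a field and $g\geq1$. Then
$$
n_g\,\lambda_g=0\quad\text{in }\CH^g(\A_{g,k}).
$$
If $k$ has characteristic zero, the order of $\lambda_g$ is $n_g$ when $g$ is even, and it is $n_g$ or $n_g/2$ when $g$ is odd. The same holds for the order of the Euler class in $H^{2g}(\Sp_{2g}(\ZZ),\ZZ)$.}
\medskip

In characteristic zero the problem is therefore solved for even $g$, and at all odd primes for every $g$. We do not decide the remaining factor $2$ for odd $g\geq3$. For $g=2$ the whole Chow ring is known (\cite{Vistoli}, \cite{Larson}, \cite{HJLTW}). What we need in that dimension is a finer, cohomological statement, which we prove directly.

The same method gives the degree zero polylogarithm of an abelian scheme in motivic cohomology with coefficients in $\ZZ[1/c]$, where $c$ is the order of the torsion points removed (Theorem \ref{Polylog}). It was constructed with rational coefficients by Kings and R\"ossler (\cite{KR}), and for $g=1$ it is the theta function of Kato (\cite{Kato}).

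The tool we use is the direct image of A.~Navarro and J.~Navarro (\cite{NN}), who obtain it by transporting the direct image of Borel-Moore homology through Ayoub's duality. It exists for every proper morphism of smooth schemes over an arbitrary base, projective or not, and for every oriented theory. So the Pontryagin product of an abelian scheme can be restricted to any stratum of the base, however singular. We show in this way that the difference of two sections is nilpotent, with no denominators (Theorem \ref{Nilpotence}). Multiplication by $m$ then becomes invertible in cohomology as soon as $m$ is inverted, and Sullivan's argument can be carried out with cycles.

Several ingredients are classical. Nilpotence for zero-cycles over an algebraically closed field is due to Bloch (\cite{Bloch}). The argument with symmetric powers of a curve comes from Voevodsky and Voisin (\cite{Voevodsky}, \cite{Voisin}), and the passage from the fibres to the base follows the pattern of Rost's nilpotence lemma (\emph{cf.} \cite{VZ}). The lower bound uses the theorem of Pappas in genus two, and Pontryagin squares.

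Section 1 collects the facts we need on duality and direct images. Section 2 proves the nilpotence theorem. Section 3 deduces the upper bound, then proves the lower bound, and ends with the polylogarithm.

\section{Preliminaries}

Schemes are separated, noetherian and of finite dimension, and smooth morphisms are of finite type. We write $\SH(X)$ for the stable motivic homotopy category of $X$, with unit $\one_X$ and with its six operations (\cite{Ayoub}, \cite{CD}).

\begin{defi}
An \emph{oriented absolute ring spectrum} $\EE$ is a commutative monoid in $\SH(\Spec\ZZ)$ with an orientation (\cite{Deglise}). Its pullback to a scheme $X$ is denoted $\EE_X$, and
$$
\EE^{p,q}(X)=\Hom_{\SH(X)}(\one_X,\EE_X(q)[p]),\qquad \EE(X)=\bigoplus_{p,q}\EE^{p,q}(X).
$$
\end{defi}

These groups do not change when $X$ is replaced by $X_{\rm red}$, and they take filtered limits of schemes with affine transition maps to colimits. Vector bundles have Chern classes, and $c_1(L\otimes L')$ is given by a formal group law in $c_1(L)$ and $c_1(L')$.

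\begin{ejem}\label{HZ}
Algebraic cobordism and homotopy $K$-theory are represented by such spectra. So is integral motivic cohomology $H^p(X,\ZZ(q))$, by \cite{Spitzweck}. If $X$ is smooth over a field or over $\ZZ$, then $H^0(X,\ZZ(0))$ is the group of locally constant integer functions, and $H^{-1}(X,\ZZ(0))=0$. If $X$ is smooth over a field, then $H^{2q}(X,\ZZ(q))=\CH^q(X)$.
\end{ejem}

\begin{parra}[Duality and direct image]\label{Direct}
The Borel-Moore homology of $\pi\colon X\to S$ is
$$
\EE^\BM_{p,q}(X/S)=\Hom_{\SH(X)}(\one_X,\pi^!\EE_S(-q)[-p]).
$$
It is covariant for proper $S$-morphisms, and it has localization sequences compatible with this covariance. If $\pi$ is smooth of relative dimension $d$, Ayoub's isomorphism $\pi^!\simeq\pi^*\wedge\Th(T_\pi)$ and the Thom isomorphism give
\begin{equation}\label{Duality}
\EE^{p,q}(X)\simeq\EE^\BM_{2d-p,d-q}(X/S).
\end{equation}
Following \cite[\S 2]{NN}, the \emph{direct image} $f_*\colon\EE(Y)\to\EE(X)$ of a proper morphism of smooth $S$-schemes is the map that corresponds under (\ref{Duality}) to the direct image in Borel-Moore homology. We use the following properties (\cite[\S 2]{NN}, \cite{Deglise}, \cite[\S 3]{Bivariant}).
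\begin{enumerate}
\item It is functorial, and $f_*(f^*\alpha\cdot\beta)=\alpha\cdot f_*\beta$.
\item It commutes with any base change $S'\to S$, and with pullback along morphisms of smooth $S$-schemes transversal to $f$.
\item For a closed immersion $i$ of codimension $d$ it is the usual Gysin map, which does not depend on $S$. One has $i^*i_*\beta=c_d(N_i)\,\beta$, and $i_*(1)=c_1(\O(Y))$ if $d=1$.
\item For projective morphisms of smooth varieties over a field, it induces the usual direct image on Chow groups.
\end{enumerate}
\end{parra}

\begin{lema}\label{Product}
Let $U\subset X$ be open, with closed complement $Z$. If $\alpha,\beta\in\EE(X)$ satisfy $\alpha|_U=0$ and $\beta|_Z=0$, then $\alpha\beta=0$.

In particular, $c_1(L)^{d+1}=0$ for any line bundle $L$ on a scheme of finite type and dimension $d$ over a field.
\end{lema}

\begin{proof}
Let $j$ and $i$ be the inclusions of $U$ and $Z$, and assume the classes homogeneous. We omit twists and shifts. By the localization triangle, $\alpha\colon\one_X\to\EE_X$ factors through $i_*\one_Z$, and $\beta$ factors through $j_!\EE_U$. Their product factors through $i_*\one_Z\wedge j_!\EE_U=0$.

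For the second statement, take for $U$ a dense open set on which $L$ is trivial, put $\alpha=c_1(L)$ and $\beta=c_1(L)^d$, and use induction on $d$.
\end{proof}

\begin{parra}[The numbers $n_g$]\label{Numbers}
By the theorem of von Staudt,
$$
n_g=2^{3+v_2(g)}\prod_{p\text{ odd},\ p-1\mid 2g}p^{1+v_p(g)}.
$$
For each prime $p$ there is an integer $m\geq2$, prime to $p$, such that $v_p(m^{2g}-1)=v_p(n_g)$. One can take $m=3$ if $p=2$, and a primitive root modulo $p^2$ otherwise.
\end{parra}

\begin{parra}[Stacks]\label{Stacks}
Over a field, $\A_g$ and the stack $\M_2^{ct}$ of stable genus two curves of compact type are quotients of smooth quasi-projective varieties by linearized actions of general linear groups. Their Chow groups are understood in the sense of \cite{EG}. In any fixed range of codimensions they are the Chow groups of a smooth quasi-projective variety that maps smoothly to the stack. It is therefore enough to prove an identity between cycle classes for families over such varieties.

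The cohomology of a complex stack means the integral cohomology of its homotopy type, which for $\A_g$ is $B\Sp_{2g}(\ZZ)$. As a real vector bundle, the dual of the Hodge bundle is the flat bundle of the standard representation. Hence the cycle class of $\lambda_g$ is, up to sign, the Euler class
$$
e_g\in H^{2g}(\Sp_{2g}(\ZZ),\ZZ).
$$
\end{parra}

\section{Nilpotence of the Pontryagin product}

In this section $\EE$ is an oriented absolute ring spectrum and $\pi\colon A\to S$ is an abelian scheme of relative dimension $g\geq1$. We write $\varepsilon$ for the zero section, $\mu$ for the addition and $[m]$ for multiplication by $m$. We do not assume that $S$ is regular or that $A$ is projective over $S$.

\begin{defi}
The \emph{Pontryagin product} on $\EE^{2g,g}(A)$ is
$$
\alpha*\beta=\mu_*(\pr_1^*\alpha\cdot\pr_2^*\beta).
$$
For a section $a\in A(S)$ we put $\langle a\rangle=a_*(1)$ and
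$$
x_n(a)=\sum_{i=0}^n(-1)^{n-i}\binom ni\langle ia\rangle\ \in\ \EE^{2g,g}(A).
$$
\end{defi}

By properties 1 and 2 of \ref{Direct}, we have $\pr_1^*\langle a\rangle\cdot\pr_2^*\langle b\rangle=(a,b)_*(1)$, so that $\langle a\rangle*\langle b\rangle=\langle a+b\rangle$. Thus $x_n(a)$ is the $n$-th Pontryagin power of $\langle a\rangle-\langle0\rangle$, and
\begin{equation}\label{Powers}
x_n(a)*x_{n'}(a)=x_{n+n'}(a).
\end{equation}
All these classes commute with base change on $S$.

\begin{lema}\label{Field}
If $S$ is the spectrum of a field $k$ and $a\in A(k)$, then $x_n(a)=0$ for some $n$.
\end{lema}

\begin{proof}
Choose a smooth, projective, geometrically connected curve $C\subset A$ through $0$ and $a$. It exists by the Bertini theorems of \cite{KA} if $k$ is infinite, and of \cite{Poonen} if $k$ is finite. Let $\gamma$ be its genus, put $n=2\gamma+1$, and let $C^{(n)}$ be its $n$-th symmetric power.

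For $c\in C(k)$, adding $c$ defines a closed immersion $\iota_c\colon C^{(r-1)}\to C^{(r)}$, whose image is a smooth divisor $D_c$. The line bundle $\O(D_c)$ is the norm of $\O_C(c)$ along the universal divisor. Hence $\iota_{c'}^*\O(D_c)\simeq\O(D_c)$ for all $c,c'\in C(k)$, including $c=c'$. On $C^{(n)}$ put
$$
u=c_1(\O(D_a)),\qquad v=c_1(\O(D_0)).
$$
By property 3 and the projection formula, applied $n$ times, $u^iv^{n-i}$ is the class of the rational point of $C^{(n)}$ that consists of $i$ copies of $a$ and $n-i$ copies of $0$. If $\sigma\colon C^{(n)}\to A$ is the sum, it follows that
$$
\sigma_*\bigl((u-v)^n\bigr)=x_n(a).
$$

Since $n>2\gamma$ and $C$ has a rational point, the Abel-Jacobi map $\rho\colon C^{(n)}\to\mathrm{Pic}^n_C$ is a projective bundle, and both $D_a$ and $D_0$ meet each fibre in a hyperplane. So $\O(D_a)\simeq\O(D_0)\otimes\rho^*L$ for a line bundle $L$ on $\mathrm{Pic}^n_C$. The formal group law shows that $u-v$ is a multiple of $\rho^*c_1(L)$. By Lemma \ref{Product}, $c_1(L)^{\gamma+1}=0$, and so $(u-v)^n=0$.
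\end{proof}

\begin{teo}\label{Nilpotence}
For any abelian scheme $A\to S$ and any section $a\in A(S)$, there is an integer $n$ such that $x_n(a)=0$ in $\EE^{2g,g}(A)$.
\end{teo}

\begin{proof}
We use noetherian induction, and we may assume that $S$ is reduced and nonempty. By Lemma \ref{Field}, some $x_n(a)$ vanishes on the fibre over a generic point of $S$. By continuity, it vanishes over a nonempty open set $U\subset S$. By induction, some $x_{n'}(a)$ vanishes over the closed complement of $U$.

Lemma \ref{Product}, applied on $A\times_SA$, gives $\pr_1^*x_n(a)\cdot\pr_2^*x_{n'}(a)=0$. Hence $x_{n+n'}(a)=0$ by (\ref{Powers}).
\end{proof}

We now apply this to the universal section.

\begin{coro}\label{Polynomial}
There is an integer $N$ such that the additive map
$$
\ZZ[t]\longrightarrow\mathrm{End}(\EE(A)),\qquad t^j\mapsto[j]_*,
$$
vanishes on the ideal generated by $(t-1)^N$. Consequently, its image $R$ is a commutative ring, finitely generated as an abelian group, and:
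\begin{enumerate}
\item For each $m\geq1$, the operator $[m]_*$ is bijective on $\EE(A)[1/m]$.
\item If $p$ is a prime and $p^r\geq N$, then $[p^r]_*-[0]_*\in pR$.
\end{enumerate}
\end{coro}

\begin{proof}
Regard $\pr_1\colon A\times_SA\to A$ as an abelian scheme, and let $a$ be the diagonal section. Then $\langle ja\rangle$ is the class of the graph of $[j]$, and the projection formula gives
$$
[j]_*\alpha=\pr_{2*}(\pr_1^*\alpha\cdot\langle ja\rangle).
$$
Choose $N$ with $x_N(a)=0$. The element $t^i(t-1)^N$ acts through the class $\langle ia\rangle*x_N(a)$, which is zero. This proves the first assertion. The image is a commutative ring because $[i]_*[j]_*=[ij]_*$.

The binomial coefficients $\binom{1/m}{j}$ lie in $\ZZ[1/m]$, and in $\ZZ[1/m][t]/(t-1)^N$ we have
$$
t=\sum_{j<N}\binom{1/m}{j}(t^m-1)^j=\sum_{j<N}c_j\,t^{mj},\qquad c_j\in\ZZ[1/m].
$$
So $\sum_jc_j[j]_*$ is inverse to $[m]_*$, which proves 1. Statement 2 follows from the congruence $t^{p^r}-1\equiv(t-1)^{p^r}$ modulo $p$.
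\end{proof}

\section{The order of $\lambda_g$}

We keep the notation of Section 2. For $m\geq1$, put
$$
b_m=\varepsilon^*[m]_*(1)\in\EE^{0,0}(S).
$$

\begin{teo}\label{Motivic}
For any abelian scheme $A\to S$, any oriented absolute ring spectrum $\EE$ and any $m\geq1$,
$$
[m]^*\langle0\rangle=\varepsilon_*(b_m)\quad\text{in }\EE^{2g,g}(A)[1/m],
$$
and
$$
(b_m-1)\,c_g(\Lie A)=0\quad\text{in }\EE^{2g,g}(S)[1/m].
$$
\end{teo}

\begin{proof}
The projection formula, used twice, gives
$$
[m]_*[m]^*\langle0\rangle=[m]_*(1)\cdot\varepsilon_*(1)=\varepsilon_*(b_m).
$$
Since $[m]\varepsilon=\varepsilon$, we also have $[m]_*\varepsilon_*(b_m)=\varepsilon_*(b_m)$. The first formula follows because $[m]_*$ is injective after inverting $m$ (Corollary \ref{Polynomial}).

Now apply $\varepsilon^*$. The left side becomes $\varepsilon^*\varepsilon_*(1)=c_g(\Lie A)$, and the right side becomes $b_m\,c_g(\Lie A)$.
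\end{proof}

\subsubsection*{The upper bound}

\begin{coro}\label{Upper}
Let $S$ be smooth over a field or over $\ZZ$, and let $A\to S$ be an abelian scheme of relative dimension $g\geq1$. Then
$$
[m]^*\langle0\rangle=m^{2g}\langle0\rangle\quad\text{in }H^{2g}(A,\ZZ(g))[1/m]
$$
for all $m\geq1$, and $n_g\lambda_g=0$ in $H^{2g}(S,\ZZ(g))$.
\end{coro}

\begin{proof}
In motivic cohomology $[m]_*(1)$ is a locally constant function. It can be computed over the generic points of $S$, where it is the degree $m^{2g}$ of $[m]$. So $b_m=m^{2g}$, and the first formula follows from Theorem \ref{Motivic}.

Since $c_g(\Lie A)=(-1)^g\lambda_g$, the same theorem shows that $(m^{2g}-1)\lambda_g$ vanishes after localizing at any prime $p\nmid m$. Choosing $m$ as in \ref{Numbers}, we see that $n_g\lambda_g$ vanishes after localizing at $p$. This holds for every $p$, so $n_g\lambda_g=0$.
\end{proof}

\subsubsection*{The lower bound}

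We now work over $\CC$. The order of a class is not preserved by products, so we keep track of a stronger property.

\begin{defi}
Let $q$ be a prime power. A class $e\in H^n(X,\ZZ)$ is \emph{sharp modulo $q$} if its image in $H^n(X,\ZZ)/q$ has order $q$.
\end{defi}

The ring $\ZZ/q$ is self-injective, so $H^n(X,\ZZ/q)=\Hom(H_n(X,\ZZ/q),\ZZ/q)$, and this group contains $H^n(X,\ZZ)/q$. Thus $e$ is sharp modulo $q$ if and only if $\langle e,z\rangle$ is a unit for some $z\in H_n(X,\ZZ/q)$. If a pullback of $e$ is sharp modulo $q$, then so is $e$. If a torsion class is sharp modulo $q$, then $q$ divides its order.

\begin{lema}\label{Sharp}
Let $q$ be a prime power, and let $\varphi$ be Euler's function.
\begin{enumerate}
\item If $q\geq3$ and $\varphi(q)$ divides $2g$, then $e_g$ is sharp modulo $q$.
\item If $e_g$ and $e_h$ are sharp modulo $q$, then so is $e_{g+h}$.
\item If $q$ is even and $e_g$ is sharp modulo $q$, then $e_{2g}$ is sharp modulo $2q$.
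\end{enumerate}
\end{lema}

\begin{proof}
1. Write $q=p^r$, and let $\zeta$ be a primitive $q$-th root of unity. The different of $\ZZ[\zeta]$ has a generator $\delta$ with $\bar\delta=-\delta$. Indeed, we can take $\delta=2^{r-1}\sqrt{-1}$ if $p=2$, and $\delta=(\zeta-\zeta^{-1})^d$ with the odd exponent $d=p^{r-1}(r(p-1)-1)$ otherwise. The form $\mathrm{Tr}(x\bar y/\delta)$ on $\ZZ[\zeta]$ is alternating, unimodular and invariant under $\zeta$.

A sum of copies of this lattice defines a homomorphism $\ZZ/q\to\Sp_{2g}(\ZZ)$, whose real representation is a sum of $g$ faithful rotations. Its Euler class is a product of $g$ generators of $H^2(\ZZ/q,\ZZ)$, so it generates $H^{2g}(\ZZ/q,\ZZ)=\ZZ/q$.

2. On $\Sp_{2g}(\ZZ)\times\Sp_{2h}(\ZZ)$ the class $e_{g+h}$ restricts to $e_g\times e_h$. Evaluate it on the product of two cycles modulo $q$ that detect $e_g$ and $e_h$.

3. Let $K$ be the chain complex of $B\Sp_{2g}(\ZZ)$, and let $u$ be a cocycle representing $e_g$. By hypothesis there is a chain $c$ of degree $2g$ with $\partial c=qb$ and $u(c)$ odd.

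Let $W$ be the standard resolution of $\ZZ$ over $\ZZ[C_2]$, with augmentation $\epsilon$ and generators $w_i$, where $\partial w_1=\tau w_0-w_0$. The homology of the subgroup $\Sp_{2g}(\ZZ)\wr C_2$ of $\Sp_{4g}(\ZZ)$ is computed by $W\otimes_{C_2}(K\otimes K)$. The external square of a Thom class is the Thom class of the external square of the bundle. Hence the restriction of $e_{2g}$ is represented by $\epsilon\otimes u\otimes u$. The chain
$$
P=w_0\otimes c\otimes c-q\,w_1\otimes b\otimes c
$$
has boundary
$$
\partial P=2q\,w_0\otimes b\otimes c-q^2\,w_1\otimes b\otimes b.
$$
As $q$ is even, $P$ is a cycle modulo $2q$. The value of $\epsilon\otimes u\otimes u$ on it is the odd number $u(c)^2$.
\end{proof}

Part 1 gives the known lower bound $n_g/2$. The additional factor $2$ is born in dimension two.

\begin{prop}\label{Genus2}
The class $e_2$ is sharp modulo $16$.
\end{prop}

\begin{proof}
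Put $X=\M_2^{ct}$. The Jacobian gives a morphism $X\to\A_2$, so it suffices to show that $8\lambda_2\notin16H^4(X)$.

The complement of $\M_2$ in $X$ is the smooth divisor
$$
i\colon\Delta=[(\M_{1,1}\times\M_{1,1})/C_2]\longrightarrow X,
$$
whose homotopy type is $B(\SL_2(\ZZ)\wr C_2)$. It is rationally acyclic, so $H^2(\Delta)$ is the character group of its fundamental group, namely $\ZZ/12\oplus\ZZ/2$. Let $\theta\in H^2(\Delta)$ be the sign character of $C_2$. It has order $2$. It is not divisible by $2$, because it is nontrivial on an element of order $2$. We shall use the Gysin sequence
\begin{equation}\label{Gysin}
H^3(X)\to H^3(\M_2)\to H^2(\Delta)\xrightarrow{\ i_*\ }H^4(X)\to H^4(\M_2).
\end{equation}

\medskip
\emph{Step 1: $120\lambda_2=i_*\theta$.}
Let $f\colon\mathcal C\to X$ be the universal curve. Its total space is smooth, and its locus of nodes $Z$ maps isomorphically onto $\Delta$.

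We apply the integral Riemann-Roch theorem \cite[Corollary 2.3]{Pappas}, as allowed by \ref{Stacks}. For a projective morphism $f$ of relative dimension one between smooth quasi-projective varieties in characteristic zero, its codimension two part for the structure sheaf reads
$$
12\,(c_1^2-2c_2)(Rf_*\O)=f_*\bigl(c_1(T_f)\,c_2(T_f)\bigr),
$$
where $T_f$ is the virtual tangent bundle. In our case $[Rf_*\O]=1-[E^\vee]$, and $T_f$ is dual to $\Omega_f=\omega_f\otimes I_Z$. So $c_1(T_f)=-c_1(\omega_f)$ and $c_2(T_f)=[Z]$. The residue trivializes $\omega_f|_Z$ once a branch of the node is chosen, and it changes sign with the branch. Thus $c_1(\omega_f|_Z)=\theta$, and we obtain
$$
12(\lambda_1^2-2\lambda_2)=i_*\theta.
$$

On the other hand, Mumford's relation gives $10\lambda_1=2[\Delta]$ on $X$ (\cite{Mumford}; see \cite{Larson} for integral coefficients). Hence $60\lambda_1^2=i_*(12\,\lambda_1|_\Delta)=0$. Multiplying the previous formula by $-5$ proves the claim.

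\medskip
\emph{Step 2: $i_*$ is injective on $H^2(\Delta)$.}
Let $\Gamma$ be the mapping class group of genus two, so that $\M_2\simeq B\Gamma$. It is rationally acyclic and $H_2(\Gamma,\ZZ)=\ZZ/2$ (\cite{Igusa}, \cite{BC}). Therefore $H^3(\M_2)=\Ext(H_2(\Gamma,\ZZ),\ZZ)$.

Consider the action on the Weierstrass points,
$$
\Gamma\longrightarrow\Sp_4(\FF_2)\simeq\mathfrak S_6.
$$
The first and third Dehn twists of a standard chain commute, and they map to disjoint transpositions. Their lifts to the spin double cover of $\mathfrak S_6$ do not commute. So the torus that they span is nonzero in $H_2(\mathfrak S_6,\ZZ)$, and $H_2(\Gamma,\ZZ)\to H_2(\mathfrak S_6,\ZZ)$ is injective.

It follows that $H^3(\mathfrak S_6,\ZZ)\to H^3(\M_2)$ is surjective. This map factors through $H^3(X)$, because the $2$-torsion of the Jacobian is a local system on all of $X$. The claim follows from (\ref{Gysin}).

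\medskip
\emph{Step 3: $H^4(\M_2)$ is killed by $120$.}
Let $w\colon Y\to\M_2$ be the \'etale cover of degree $6$ that marks a Weierstrass point, and let $h\in H^2(Y)$ be the class of the cotangent line at that point. The $\CC^\times$-bundle of nonzero tangent vectors is the space of curves
$$
y^2=x^5+a_2x^3+a_3x^2+a_4x+a_5
$$
with nonzero discriminant. This is a classifying space for the braid group on five strands, whose groups $H^2$ and $H^4$ vanish (\cite{Arnold}). By the Gysin sequence of this bundle, $H^2(Y)$ is generated by $h$, and $H^4(Y)$ by $h^2$.

The canonical map embeds $Y$ in the bundle $p\colon\PP(E)\to\M_2$ of rank one quotients of $E$, with $h=c_1(\O(1))$. Its image is cut out by a section of $\Sym^6E\otimes(\det E)^{-2}$ (\cite{Vistoli}). Since $p_*h^2=\lambda_1$ and $p_*h^3=\lambda_1^2-\lambda_2$,
$$
w_*(h^2)=p_*\bigl(h^2(6h-2\lambda_1)\bigr)=4\lambda_1^2-6\lambda_2.
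$$
On $\M_2$ we have $10\lambda_1=0$ and $120\lambda_2=0$ by Step 1, so this class is killed by $20$. For any $y\in H^4(\M_2)$, the class $6y=w_*w^*y$ is a multiple of it. Hence $120y=0$.

\medskip
To conclude, suppose that $8\lambda_2=16y$ with $y\in H^4(X)$. By Step 3 and (\ref{Gysin}), $120y=i_*\eta$ for some $\eta\in H^2(\Delta)$. Then Step 1 gives
$$
i_*\theta=120\lambda_2=240y=i_*(2\eta).
$$
By Step 2, $\theta=2\eta$, which is impossible.
\end{proof}

\begin{teo}\label{Main}
Let $k$ be a field and $g\geq1$. Then $n_g\lambda_g=0$ in $\CH^g(\A_{g,k})$.

If $k$ has characteristic zero, the order of $\lambda_g$ is $n_g$ when $g$ is even, and it is $n_g$ or $n_g/2$ when $g$ is odd. The same holds for the order of $e_g$ in $H^{2g}(\Sp_{2g}(\ZZ),\ZZ)$.
\end{teo}

\begin{proof}
The first statement follows from Corollary \ref{Upper} and \ref{Stacks}. It implies that $n_ge_g=0$.

Let $k$ have characteristic zero. A relation $d\lambda_g=0$ over $k$ holds over a finitely generated subfield, which embeds in $\CC$. So it implies $de_g=0$, and it remains to bound the order of $e_g$ from below.

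By \ref{Numbers}, each prime power $q\geq3$ that divides $n_g/2$ satisfies $\varphi(q)\mid2g$. As $4$ divides $n_g/2$, Lemma \ref{Sharp}.1 shows that $n_g/2$ divides the order of $e_g$.

Now let $g=2^vs$, with $v\geq1$ and $s$ odd. By Proposition \ref{Genus2} and Lemma \ref{Sharp}.3, the class $e_{2^v}$ is sharp modulo $2^{v+3}$. By Lemma \ref{Sharp}.2, so is $e_g$. Since $2^{v+3}$ is the $2$-primary part of $n_g$, the order of $e_g$ is $n_g$.
\end{proof}

\begin{obser}
For even $g$, the class $(n_g/2)\,e_g$ is therefore nonzero, although by \cite{EM} it vanishes on every finite subgroup of $\Sp_{2g}(\ZZ)$. For odd $g$, products starting from Proposition \ref{Genus2} do not improve the bound $n_g/2$, since one of the factors has odd dimension.
\end{obser}

\subsubsection*{The polylogarithm}

Let $S$ be smooth over a field or over $\ZZ$, let $c\geq2$ be invertible on $S$, and put $\Lambda=\ZZ[1/c]$. We write $H^p(X,\Lambda(q))$ for $H^p(X,\ZZ(q))\otimes\Lambda$. By (\ref{Duality}), the localization sequence of Borel-Moore homology for $A[c]\subset A$ becomes
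\begin{multline}\label{Residue}
H^{2g-1}(A,\Lambda(g))\to H^{2g-1}(A-A[c],\Lambda(g))\\
\xrightarrow{\ \partial\ }H^0(A[c],\Lambda)\to H^{2g}(A,\Lambda(g)).
\end{multline}
For $a\geq1$ prime to $c$, let $\tr_a$ be the restriction to $A-A[ac]$ followed by the direct image along $[a]\colon A-A[ac]\to A-A[c]$. We have $\tr_a\tr_{a'}=\tr_{aa'}$. The sequence (\ref{Residue}) is equivariant if we let $a$ act on the other terms by $[a]_*$.

Let $D\in H^0(A[c],\Lambda)$ be the function equal to $c^{2g}-1$ on the zero section and to $-1$ elsewhere. It represents the cycle $c^{2g}[0]-A[c]$.

\begin{teo}\label{Polylog}
There is a unique class
$$
\Theta_c\in H^{2g-1}(A-A[c],\Lambda(g))
$$
such that $\partial\Theta_c=D$ and $\tr_a\Theta_c=\Theta_c$ for all $a\geq1$ prime to $c$.
\end{teo}

\begin{proof}
The image of $D$ in $H^{2g}(A,\Lambda(g))$ is $c^{2g}\langle0\rangle-[c]^*\langle0\rangle$, which vanishes by Corollary \ref{Upper}. So $D=\partial\Theta'$ for some class $\Theta'$.

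Put $M=H^{2g-1}(A,\Lambda(g))$. The operator $[0]_*=\varepsilon_*\pi_*$ is zero on $M$, because it factors through $H^{-1}(S,\Lambda(0))=0$. Let $R'\subset\mathrm{End}(M)$ be the $\Lambda$-algebra generated by all the $[j]_*$, and let $R''$ be the subalgebra generated by the $[a]_*$ with $a$ prime to $c$. Both are finite over $\Lambda$, by Corollary \ref{Polynomial}.

We claim that the elements $[a]_*-1$ generate the unit ideal of $R''$. Otherwise they lie in a maximal ideal of $R''$, and hence, by lying over, in a maximal ideal $\mathfrak m$ of $R'$. Its residue characteristic is a prime $p\nmid c$, so $[p^r]_*\equiv1$ modulo $\mathfrak m$ for all $r$. But $[p^r]_*\in pR'\subset\mathfrak m$ for large $r$, by Corollary \ref{Polynomial}.2. This is a contradiction.

Thus there is a polynomial $\phi$ in the operators $\tr_a$, lying in the ideal generated by the $\tr_a-1$, that acts as the identity on the image of $M$. Put
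$$
\Theta_c=(1-\phi)\Theta'.
$$
Since $D$ is fixed by each $[a]_*$, we have $\partial\Theta_c=D$, and $(\tr_a-1)\Theta'$ lies in the image of $M$. Hence
$$
(\tr_a-1)\Theta_c=(1-\phi)(\tr_a-1)\Theta'=0.
$$
Finally, the difference of two solutions is killed by $\phi$, because it is invariant, and it is fixed by $\phi$, because it comes from $M$. So it is zero.
\end{proof}

\end{document}
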